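\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,xspace}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{strategy}[theorem]{Strategy}

\newcommand{\Builder}{\textsf{Builder}\xspace}
\newcommand{\Po}{\mathrm{Po}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}

\title{The time needed to build an $F$-factor\\ in the semi-random graph process is uncomputable}
\author{Claude}
\date{Autonomous unpublished manuscript}

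\begin{document}
\maketitle

\begin{abstract}
In each round of the \emph{semi-random graph process} on $n$ vertices, a player called \Builder is shown a uniformly random vertex and joins it to a vertex of his choice. Ben-Eliezer, Gishboliner, Hefetz and Krivelevich proved that he can build any spanning graph of bounded degree in $O(n)$ rounds. They asked whether an optimal leading constant exists for clique factors and Hamilton cycles, and what its value is.

We study this question for $F$-factors, where $F$ is an arbitrary fixed graph. We show that the optimal number of rounds is always $(\alpha_F+o(1))n$ for a constant $\alpha_F$. Our main result is that this constant is uncomputable: no algorithm, given a connected bipartite graph $F$ and a rational $\eps>0$, finds $\alpha_F$ to within $\eps$. More precisely, this task is Turing equivalent to the halting problem. It follows that the rate of convergence to $\alpha_F$ has no computable bound, and that some true lower bounds on these constants are unprovable in ZFC, if ZFC is consistent. The proof is a reduction from the undecidability theorem of Bowen, Chapman, Lubotzky and Vidick which underlies the disproof of the Aldous--Lyons conjecture.
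\end{abstract}

\section{Introduction}\label{sec:intro}

The \emph{semi-random graph process}, suggested by Michaeli and first studied in \cite{BHKPSS}, is a one-player game that starts from the empty graph on $[n]$. In every round the player, \Builder, is \emph{offered} a vertex $v$, chosen uniformly and independently of the past. Before seeing the next offer he selects another vertex $u$ and adds the edge $\{v,u\}$. He wants his graph to have a given monotone property with high probability (w.h.p.) after as few rounds as possible.

Answering a question of Alon, Ben-Eliezer, Gishboliner, Hefetz and Krivelevich \cite{BGHK} showed that $O(n)$ rounds suffice for every spanning graph of bounded degree. This settled the order of magnitude and left the leading constant. In \cite[Problems 1.5 and 1.6]{BGHK} they asked, for Hamilton cycles and for $K_r$-factors, whether an optimal constant exists and what it equals. Recall that an \emph{$F$-factor} is a collection of vertex-disjoint copies of $F$ covering all the vertices. The general form of the factor problem is the following.

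\begin{question}\label{q:main}
Let $F$ be a fixed graph. Is the number of rounds needed to build an $F$-factor equal to $(\alpha_F+o(1))n$ for some constant $\alpha_F$? If so, how can $\alpha_F$ be found from $F$?
\end{question}

Much of the later work on the process is about such constants. MacRury and Surya \cite{MS} proved that they exist for perfect matchings and for Hamilton cycles. Gao, MacRury and Pra\l{}at \cite{GMP} showed that $0.93261\le\alpha_{K_2}\le1.20524$. The Hamilton cycle constant lies between $1.26575$ and $1.81696$; see Frieze, Gao, MacRury, Pra\l{}at and Sorkin \cite{FGMPS}. Parczyk and Schinzel \cite{PS} build a triangle factor in $2.929329n$ rounds. Anastos, Collares, Erde, Kang, Schmid and Sorkin \cite{ACEKSS} proved that every graph of maximum degree $\Delta$ can be built in $(1+o_\Delta(1))\Delta n/2$ rounds, which is asymptotically optimal for regular graphs as $\Delta\to\infty$.

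The numerical bounds above come from tracking finitely many local configurations, usually by differential equations. One might hope that tracking more and more configurations brings the upper and lower bounds together, so that $\alpha_F$ can be found to any accuracy, at least in principle. We show that no method achieves this for all $F$.

\paragraph{The constant exists}
The first part of Question~\ref{q:main} has a positive answer. Whenever we discuss $F$-factors, $n$ is divisible by $|V(F)|$.

\begin{theorem}\label{thm:exists}
For every graph $F$ there is a constant $\alpha_F$ such that the following holds for every $\eps>0$. \Builder has a strategy that w.h.p.\ builds an $F$-factor within $(\alpha_F+\eps)n$ rounds, and every strategy w.h.p.\ fails to do so within $(\alpha_F-\eps)n$ rounds. Moreover, there is an algorithm that, given $F$, lists a sequence of rational numbers whose infimum is $\alpha_F$.
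\end{theorem}

In particular, the constants sought in \cite[Problem 1.6]{BGHK} exist for all $r$. The proof is short, and follows the plan that MacRury and Surya \cite{MS} used for $F=K_2$.

\paragraph{Main result: the constant cannot be computed}
The second part of Question~\ref{q:main} has a negative answer.

\begin{theorem}\label{thm:main}
There is no algorithm that, given a connected bipartite graph $F$ and a rational $\eps>0$, outputs a rational number within $\eps$ of $\alpha_F$. In fact, this task is Turing equivalent to the halting problem.
\end{theorem}

The rules of the game are fixed here, and the target is described by a single uncoloured graph. For each $n$, optimal play can be computed by backward induction. Thus the least number $m_F(n)$ of rounds in which \Builder can build an $F$-factor with probability at least $1/2$ is computable, and $m_F(n)/n\to\alpha_F$ by Theorem~\ref{thm:exists}. One cannot tell, however, when $n$ is large enough. Likewise, every true inequality $\alpha_F<a$ with $a$ rational has a finite certificate, but lower bounds need not have proofs at all.

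\begin{corollary}\label{cor:main}
\leavevmode
\begin{enumerate}
\item[(a)] There is no computable function $n_0(F,\eps)$ such that $|m_F(n)/n-\alpha_F|\le\eps$ for all $n\ge n_0(F,\eps)$.
\item[(b)] If ZFC is consistent, then there are a connected bipartite graph $F$ and a rational number $a$ such that the inequality $\alpha_F>a$ is true but not provable in ZFC.
\end{enumerate}
\end{corollary}

Theorem~\ref{thm:main} is about the map $F\mapsto\alpha_F$. It does not assert that any single $\alpha_F$ is an uncomputable real number, and it does not determine the constants for cliques or Hamilton cycles. The graphs in our proof have large degrees, and the accuracy $\eps$ depends on the instance. This suggests the following.

\begin{problem}
Is $\alpha_{K_2}$ a computable number? Is there an algorithm that finds $\alpha_F$ to within $1$ for every $F$?
\end{problem}

\paragraph{Comparison with the offline setting}
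If \Builder sees all offers in advance, he only needs an orientation of the target whose out-degrees are dominated by the numbers of offers \cite[Proposition 4.1]{BHKPSS}. For an $F$-factor and $\lambda n$ rounds, this amounts to a finite linear program with one variable for each orientation of $F$. The phenomenon in Theorem~\ref{thm:main} is therefore caused by the online nature of the game.

\subsection{Related Work: Undecidability for Sparse Graphs}

Cs\'oka \cite{Csoka} showed that it is undecidable whether there are bounded-degree graphs in which the proportion of vertices with a neighbourhood from a given list tends to $1$. That result gives no computable gap between the two cases, and our reduction needs one. A gap is provided by the work of Bowen, Chapman, Lubotzky and Vidick \cite{BCLV} and Bowen, Chapman and Vidick \cite{BCV}, who strengthened the theorem $\mathsf{MIP}^*=\mathsf{RE}$ \cite{JNVWY} in order to disprove the Aldous--Lyons conjecture. We use their theorem as a black box. Lyons, Terlov and Vidny\'anszky \cite{LTV} showed that the regularity lemma for bounded-degree graphs has no computable bound, and our Lemma~\ref{lem:local} is a routine translation of \cite{BCLV,BCV} into the language of local statistics used there.

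Our contribution is the passage from local statistics to the semi-random process. An $F$-factor has components of bounded size, so it is not evident that \Builder ever gains from constructing a large connected graph with prescribed local structure. We design $F$ so that he does gain, and we prove that no other strategy gives him the same advantage.

\subsection{Paper Organization and Notation}

Section~\ref{sec:prelim} collects the quoted results and two general-purpose strategies. Section~\ref{sec:main} contains the reduction and the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}. Theorem~\ref{thm:exists} is proved in Section~\ref{sec:exists}, which does not depend on Section~\ref{sec:main}. Asymptotic statements refer to $n\to\infty$ with $F$ and all other parameters fixed. We write $|\Gamma|$ for the number of vertices of a graph $\Gamma$. The \emph{ball} $B_R(\Gamma,v)$ is the graph, rooted at $v$, that consists of the vertices within distance $R$ of $v$ and the edges having an end within distance $R-1$ of $v$. Rooted graphs are considered up to isomorphism.

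\section{Preliminaries}\label{sec:preliminary}\label{sec:prelim}

We mostly work in continuous time. Each vertex is offered at the points of its own Poisson process of rate $1$, independently of all other vertices. By time $\tau$ there have w.h.p.\ been $(\tau+o(1))n$ rounds, and in the discrete process \Builder can sample the times of the rounds himself. Hence the two versions have the same threshold constants. When a strategy does not specify what to do with an offer, \Builder adds an arbitrary edge and ignores it.

For $\xi\sim\Po(x)$, an integer $j\ge1$ and $y\ge x$, we have
\begin{equation}\label{eq:poisson1}
e^{-x}\frac{x^j}{j!}\le\PP[\xi\ge j]\le\frac{x^j}{j!},\qquad \EE\big[\xi\mathbf 1_{\xi>j}\big]=x\,\PP[\xi\ge j],
\end{equation}
and
\begin{equation}\label{eq:poisson2}
\PP[\xi\ge j-1]\le\Big(1+\frac jx\Big)\PP[\xi\ge j],\qquad \PP[\Po(y)\ge j]\le\Big(\frac yx\Big)^j\PP[\xi\ge j].
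\end{equation}
The last inequality follows by rescaling the integral $\PP[\Po(y)\ge j]=\int_0^y z^{j-1}e^{-z}\,dz/(j-1)!$.

A \emph{challenge} on $k$ generators is a finite set $K$ of words in the free group of rank $k$, together with a family of subsets of $K$. Let $\sigma=(\sigma_1,\dots,\sigma_k)$ be permutations of a finite non-empty set $X$. A point $x\in X$ \emph{passes} the challenge if $\{w\in K: w(\sigma)x=x\}$ belongs to the family. A \emph{subgroup test} is a probability distribution with positive rational weights on finitely many challenges. Its \emph{sofic value} is the supremum, over all $X$ and $\sigma$, of the probability that a uniformly random point passes a random challenge.

\begin{theorem}[\cite{BCLV,BCV}]\label{thm:AL}
There is an algorithm that, given a Turing machine $M$, outputs a subgroup test and a rational $\delta_0\in(0,1)$, such that the sofic value of the test is $1$ if $M$ halts and is at most $1-\delta_0$ otherwise.
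\end{theorem}

We also use Montgomery's robustly matchable graphs.

\begin{lemma}[{\cite[Lemma 10.7]{Montgomery}}]\label{lem:template}
For every large enough $m$ there is a bipartite graph of maximum degree at most $100$ with classes $X$ and $Y\cup Z$, where $|X|=3m$ and $Y,Z$ are disjoint sets of size $2m$, such that for every $Z'\subseteq Z$ of size $m$ there is a perfect matching between $X$ and $Y\cup Z'$.
\end{lemma}

The next lemma says that \Builder can quickly complete a small number of tasks, provided each can be carried out in many disjoint places. It is modelled on the iteration in \cite[Section 3]{BGHK}.

\begin{lemma}\label{lem:requests}
From an integer $k\ge1$ and a rational $\tau>0$ one can compute a rational $c=c(k,\tau)\in(0,1/2]$ with the following property. Suppose we are given $N$ disjoint sets of at most $k$ vertices, called \emph{teams}, and at most $cN$ \emph{requests}. Suppose that a team can serve a request by joining each of its members to at most $k$ other vertices, which are specified in advance for each team and request. Then, using only offers of team members, \Builder can have all requests served by distinct teams within time $\tau$, with probability tending to $1$ as $N\to\infty$.
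\end{lemma}

\begin{proof}
Put $x_j=c2^{-j}$ and $s_j=x_j^{1/(2k^2)}$. For small $c$ we have $\sum_{j\ge0}s_j\le\tau$. \Builder plays in stages $j=0,1,\dots$, where stage $j$ has length $s_j$. Suppose that at most $x_jN$ requests are unserved when stage $j$ starts. At least $N/2$ teams have not served a request, so he can allot $\lfloor1/(2x_j)\rfloor$ of them to each unserved request. During the stage, each team works on the request to which it is allotted. A team certainly finishes if each member is offered $k$ times, which has probability at least
\[
(e^{-1}s_j^k/k!)^k=(e\cdot k!)^{-k}x_j^{1/2}.
\]
If some team allotted to a request finishes, then one such team is chosen to serve it. So the requests stay unserved independently, each with probability at most
\[
\exp\big(-(e\cdot k!)^{-k}x_j^{1/2}\lfloor1/(2x_j)\rfloor\big)\le x_j^2/16,
\]
provided $c$ is small. Both conditions on $c$ are effective.

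The probability that more than $x_{j+1}N$ requests survive stage $j$ is therefore at most $2^{x_jN}(x_j^2/16)^{x_jN/2}=(x_j/2)^{x_jN}$. Only the $O(\log N)$ stages with $x_jN\ge1$ matter. For each of them the bound is at most $2^{-\sqrt N}$ if $x_j\ge N^{-1/2}$, and at most $N^{-1/2}$ otherwise. A union bound finishes the proof.
\end{proof}

Our target graph will contain a long path, whose purpose is to use up all leftover vertices. The next lemma lets \Builder prepare these paths before he knows which vertices will be left over.

\begin{lemma}\label{lem:paths}
There are absolute rational constants $c_0,\lambda_0>0$, and for every rational $t>0$ one can compute a rational $c_1=c_1(t)\in(0,1)$, such that the following holds. Let $O\subseteq[n]$ have size $\lfloor c_0n\rfloor$, and let $h,\ell,u$ be positive integers with $h\le c_1n$, $u\le|O|$ and $h\ell=n-u$. \Builder plays for a period of length $\lambda_0$, is later given vertices $z_1,\dots,z_h\in O$, and then plays for a period of length $t$. Without using any offers of vertices of $O$, he can ensure that w.h.p.\ the following is true. For every $O'\subseteq O$ of size $u$, the set $[n]\setminus O'$ can be partitioned into $h$ paths on $\ell$ vertices each, such that the $i$th path has an end adjacent to $z_i$.
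\end{lemma}

\begin{proof}
Take $c_0=c(101,1)/100$ and $c_1=c_0\,c(2,t)/4$. Fix a set $Q$ of $|O|$ vertices outside $O$, and let $m=|O\cup Q|$. Then $2h\le c(2,t)|Q|$ and $u+2h\le m$. Consider the graph from Lemma~\ref{lem:template}. Identify $m$ elements of $Z$ with $O\cup Q$, identify $u+2h$ other elements of $Z$ with new vertices of $[n]$, and delete the rest of $Z$. Identify $Y$ with $2m$ further vertices. Let $I\subseteq[n]$ be the resulting set of $3m+u+2h$ vertices. Each $x\in X$ has a neighbourhood $N(x)\subseteq I$ of size at most $100$. If any $u+2h$ vertices of $O\cup Q$ are removed from $I$, then the remaining vertices can be listed as $(y_x)_{x\in X}$ with $y_x\in N(x)$.

Split $X$ as evenly as possible into $h$ sequences, called \emph{chains}, of lengths $s_1,\dots,s_h$. Since $h\ell\ge n/2$, we have $1\le s_i\le6m/h\le24c_0\ell\le\ell/6$, and so $\ell-2-3s_i\ge1$.

In the first period, \Builder applies Lemma~\ref{lem:requests} twice, with $k=101$ and $\tau=1$. The teams are single unused vertices outside $I$, of which there are always at least $n/2$. The first application gives, for each $x\in X$, a vertex $b_x$ adjacent to all of $N(x)$. The second gives a vertex $a_x$ adjacent to all of $N(x)$ and, if $x$ has a predecessor $x'$ in its chain, also to $b_{x'}$. The number of unused vertices outside $I$ is now
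\[
n-u-2h-9m=\sum_{i=1}^h(\ell-2-3s_i).
\]
\Builder builds a Hamilton path on these vertices, which w.h.p.\ takes at most an absolute constant time \cite{BHKPSS,BGHK}. This determines $\lambda_0$. He cuts the path into $h$ segments, the $i$th of which has $\ell-2-3s_i$ vertices.

In the second period he applies Lemma~\ref{lem:requests} with $k=2$ and $\tau=t$, the teams being the single vertices of $Q$. For each $i$ he obtains two vertices $q_i,q_i'\in Q$. The vertex $q_i$ is adjacent to $z_i$ and to $a_x$, where $x$ is first in chain $i$. The vertex $q_i'$ is adjacent to $b_x$, where $x$ is last in chain $i$, and to an end of the $i$th segment.

Given $O'$, remove $O'$ and all $q_i,q'_i$ from $I$, and list the rest as $(y_x)_{x\in X}$. The $i$th path starts at $q_i$, passes through $a_x,y_x,b_x$ for each $x$ of chain $i$ in turn, and continues through $q_i'$ to the $i$th segment.
\end{proof}

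\section{Encoding the Halting Problem in a Factor}\label{sec:main}

The main work of the paper is the proof of the following proposition.

\begin{proposition}\label{prop:reduction}
There is an algorithm that, given a Turing machine $M$, outputs rationals $a<b$ and a finite family $\mathcal F$ of connected bipartite graphs with the following properties.
\begin{enumerate}
\item[(a)] If $M$ halts, then for some $F\in\mathcal F$, \Builder can w.h.p.\ build an $F$-factor by time $a$.
\item[(b)] If $M$ does not halt, then for every $F\in\mathcal F$ and every strategy, w.h.p.\ there is no $F$-factor at time $b$.
\end{enumerate}
\end{proposition}

Here is the idea. From $M$ we obtain a list $\cB$ of balls, such that $M$ halts exactly when there are regular graphs almost all of whose balls are in $\cB$. The graph $F$ has special vertices of very high degree, called \emph{keys}. Vertices that receive enough offers to be keys are so rare that almost none can be identified until shortly before the deadline. Each key must be joined to many \emph{bodies}, which are blown-up members of $\cB$, through a vertex of the body called its \emph{port}. Bodies are too expensive to build at the last moment. So \Builder has to prepare many potential ports in advance, and use those that happen to be offered after the keys have appeared.

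Only a small fraction of the potential ports are offered in time. It therefore pays to let the prepared bodies overlap, since the few that are used will still be mostly disjoint. The best possible overlap occurs when the bodies are the balls of one regular graph. If $M$ does not halt, then there is no such graph, and \Builder loses a definite fraction of the potential ports.

\subsection{From Turing Machines to Regular Graphs}

\begin{lemma}\label{lem:local}
From a Turing machine $M$ one can compute integers $\Delta\ge3$ and $R\ge2$, a rational $\delta\in(0,1)$, and a finite non-empty set $\cB$ of rooted graphs with the following properties. Each $B\in\cB$ has maximum degree $\Delta$ and equals the ball of radius $R$ about its root, and its vertices within distance $R-1$ of the root have degree exactly $\Delta$. Call a vertex $v$ of a graph $\Gamma$ \emph{legal} if $B_R(\Gamma,v)\in\cB$.
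\begin{enumerate}
\item[(a)] If $M$ halts, then for every $\eta>0$ there is a finite $\Delta$-regular graph $\Gamma$ with at least $(1-\eta)|\Gamma|>0$ legal vertices.
\item[(b)] If $M$ does not halt, then every finite graph $\Gamma$ of maximum degree at most $\Delta$ has at least $\delta|\Gamma|$ vertices that are not legal.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:AL}. Suppose the test has $k\ge1$ generators and its words have length at most $s$. Put $\Delta=2k+1$, $\rho=\Delta+4k+4$ and $R=3s+2\rho+4$.

For $0\le j\le2k$, let $J_j$ be the following graph on $\mathbb Z_r$, where $r=\Delta+2+2j$. Join all pairs at cyclic distance at most $k$, and join $i$ to $i+(r-1)/2$ for $0\le i\le(r-3)/2$. Then $J_j$ is connected and has no cut edge. One of its vertices has degree $\Delta-1$ and the others have degree $\Delta$. In any graph, a \emph{$j$-tag} at a vertex $v$ is an induced copy of $J_j$ avoiding $v$, whose only edge to the rest of the graph joins its exceptional vertex to $v$.

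Given permutations $\sigma_1,\dots,\sigma_k$ of $X$, define a graph $\Gamma(\sigma)$ as follows. For each $x\in X$ and $i\in[k]$, add new vertices $a_{x,i},b_{x,i}$ and the three edges of the walk $x,a_{x,i},b_{x,i},\sigma_i(x)$. Attach one $0$-tag at each $x\in X$. Attach $\Delta-2$ tags of type $2i-1$ at each $a_{x,i}$, and $\Delta-2$ tags of type $2i$ at each $b_{x,i}$. This graph is simple and $\Delta$-regular. It has no other tags: its only cut edges are the attaching edges of the tags just described, and the far side of each of these contains another cut edge.

Now let $\Gamma$ be any graph of maximum degree at most $\Delta$. A \emph{point} is a vertex with a $0$-tag. An \emph{$i$-arc} from a point $x$ to a point $y$ is a walk $x,a,b,y$ in which $a$ has a $(2i-1)$-tag and $b$ has a $2i$-tag. A point is \emph{proper} if, for every $i$, exactly one $i$-arc starts there and exactly one ends there. The $i$-arcs between proper points define a partial injection on the set of points. Extend it arbitrarily to a permutation $\sigma_i$ of that set. Call a vertex $v$ \emph{good} if both of the following hold.
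\begin{itemize}
\item There is a point within distance $\rho$ of $v$.
\item If $v$ is a point, then all points within distance $3s$ of $v$ are proper, and $v$ passes every challenge.
\end{itemize}
When all points within distance $3s$ of a point $v$ are proper, every word of the test can be traced from $v$ along arcs. So whether $v$ is good does not depend on the extension, and can be decided from $B_R(\Gamma,v)$. Let $\cB$ consist of all rooted graphs that satisfy the degree and radius conditions of the lemma and have a good root. Legal vertices are then good.

In $\Gamma(\sigma)$, the only vertices that are not legal are the points of $X$ that fail some challenge. In particular $\cB\ne\emptyset$. If the sofic value is $1$, the proportion of such points can be made arbitrarily small, which proves (a).

For (b), let $\delta=\delta_0/(2\Delta^{\rho+1})$, and suppose that fewer than $\delta|\Gamma|$ vertices of $\Gamma$ are not legal. At least half of the vertices are within distance $\rho$ of a point, so there are at least $|\Gamma|/(2\Delta^{\rho+1})$ points. Hence more than a $1-\delta_0$ fraction of the points are legal, and these pass every challenge. The sofic value thus exceeds $1-\delta_0$, so $M$ halts.
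\end{proof}

For the rest of this section fix $M$, and with it $\Delta,R,\delta,\cB$. Put
\[
L=\Delta^{2R+1},\qquad \gamma=\frac{\delta}{25\Delta^2L}.
\]
In a graph of maximum degree at most $\Delta$, at most $L$ vertices are within distance $2R$ of any given vertex. Also, each $B\in\cB$ has at most $L$ edges.

For an even integer $d$ and a graph $\Gamma$, define a $d$-uniform hypergraph $\Gamma^{(d)}$ as follows. Replace the vertices of $\Gamma$ by disjoint sets of size $d/2$, called \emph{clusters}, and replace each edge by the union of the clusters of its ends. A vertex of a $d$-uniform hypergraph $\cH$ is a \emph{potential port} if, for some $B\in\cB$, it lies in the root cluster of a (not necessarily induced) copy of $B^{(d)}$ in $\cH$.

A potential port has degree at least $\Delta$. So a set of potential ports that meets $e$ edges has size at most $de/\Delta$. If $M$ does not halt, this bound can be improved by a factor that does not depend on $d$.

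\begin{lemma}\label{lem:ports}
Suppose that $M$ does not halt. Let $C$ be a set of potential ports in a finite $d$-uniform hypergraph $\cH$, and let $e$ be the number of edges meeting $C$. Then $|C|\le(1-\gamma)de/\Delta$.
\end{lemma}

\begin{proof}
Suppose that $\Delta|C|>(1-\gamma)de$. Then $e\ge1$. Let $\cH'$ consist of the edges meeting $C$. For each $c\in C$ fix $B_c\in\cB$ and a copy of $B_c^{(d)}$ in $\cH$ with $c$ in its root cluster. Call a vertex \emph{exact} if it is in $C$ and has degree exactly $\Delta$ in $\cH$.

Every vertex $x$ that is not exact satisfies
\[
\deg_{\cH'}(x)-\Delta\mathbf 1_{x\in C}\ge\deg_{\cH'}(x)/(\Delta+1).
\]
The left-hand side vanishes for exact vertices, and its sum over all vertices is $de-\Delta|C|<\gamma de$. So the $\cH'$-degrees of the non-exact vertices sum to at most $(\Delta+1)\gamma de$. Call an edge of $\cH'$ \emph{sound} if it has fewer than $d/4$ non-exact vertices. The number of unsound edges of $\cH'$ is at most $4(\Delta+1)\gamma e\le e/2$.

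For an exact vertex $c$, let $K(c)$ be the intersection of the $\Delta$ edges containing $c$. All these edges belong to the copy fixed for $c$. Hence $K(c)$ is the root cluster of that copy, it has size $d/2$, and it is contained in exactly $\Delta$ edges of $\cH$. If $c'\in K(c)$ is exact, then $c'$ lies in the same $\Delta$ edges as $c$, so $K(c')=K(c)$. Call $K(c)$ a \emph{core} if it contains more than $d/4$ exact vertices. Distinct cores share no exact vertex, so each edge contains at most three cores.

We claim that if $c$ is an exact vertex of a sound edge $g$, then both $K(c)$ and $g\setminus K(c)$ are cores. Each of these sets contains more than $d/4$ exact vertices, so $K(c)$ is a core. Let $c'\in g\setminus K(c)$ be exact. In the copy fixed for $c$, the set $g\setminus K(c)$ is the cluster of a neighbour of the root. As $R\ge2$, it is the intersection of $\Delta$ edges of that copy. These must be the $\Delta$ edges containing $c'$, so $g\setminus K(c)=K(c')$. This proves the claim.

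Let $\Gamma$ be the graph whose vertices are the cores, two cores being adjacent when their union is an edge of $\cH$. Its maximum degree is at most $\Delta$. By the claim it has at least $e/2$ edges, so $|\Gamma|\ge e/\Delta$. Also by the claim, a core of degree less than $\Delta$ is contained in an unsound edge of $\cH'$. The number of such cores is thus at most
\[
12(\Delta+1)\gamma e\le24\Delta^2\gamma|\Gamma|.
\]
Consequently, all but at most $24\Delta^2L\gamma|\Gamma|<\delta|\Gamma|$ cores $K(c)$ have the property that every core within distance $R-1$ of $K(c)$ has degree $\Delta$.

Take such a core $K(c)$, and consider the copy of $B_c^{(d)}$ fixed for $c$. Let $v\in V(B_c)$ be within distance $R-1$ of the root, and suppose that its cluster is a core of degree $\Delta$. The $\Delta$ edges of $\cH$ containing this cluster all belong to the copy. Hence its neighbours in $\Gamma$ are precisely the clusters of the neighbours of $v$. By induction on the distance from the root, the map that sends each vertex to its cluster is an isomorphism from $B_c$ to $B_R(\Gamma,K(c))$. So $K(c)$ is legal. Thus fewer than $\delta|\Gamma|$ vertices of $\Gamma$ are not legal, contradicting Lemma~\ref{lem:local}(b).
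\end{proof}

\subsection{The Target Graphs}

\begin{setting}\label{setting}
Let $c_0,\lambda_0$ and $c_1(\cdot)$ be as in Lemma~\ref{lem:paths}. Put $\eps=\min\{\gamma/30,c_0/4\}$. Choose an integer $\lambda\ge\max\{10\Delta/\eps^2,2\lambda_0\}$ and an even integer $d\ge\lambda\Delta/\eps^2$. Put
\[
t=\frac{\eps}{Ld},\qquad T_0=\lambda-\eps t,\qquad T_1=\lambda+(1+\eps)t,\qquad p=\PP[\Po(\lambda)\ge d].
\]
Choose a perfect square $D\ge10|\cB|Ld\lambda/\eps$ such that, with $q=\PP[\Po(\lambda)\ge D]$,
\begin{gather}
q<\frac{\eps\,pdt\,c_1(t)}{\Delta D^8},\qquad 5D^4<t\cdot(\sqrt D)!,\label{eq:D1}\\
T_1\,\PP[\Po(T_1)\ge2D]<\frac{\eps q}{20D},\qquad \PP[\Po(T_0)\ge D-\sqrt D]<\frac{\eps q}{20D}.\label{eq:D2}
\end{gather}
Finally, choose integers $f$ and $W$ such that, with $\kappa=D^3/f$,
\begin{equation}\label{eq:fW}
\frac{\eps q}{20}\le\kappa\le\frac{\eps q}{10},\qquad 1-13\eps\le\frac{\kappa D^2\Delta W}{pdt}\le1-12\eps .
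\end{equation}
\end{setting}

These choices can be made by an algorithm. Indeed, \eqref{eq:poisson1} shows that \eqref{eq:D1} holds for all large $D$. It also gives
\[
\frac{\PP[\Po(T_1)\ge2D]}{q}\le e^\lambda\frac{(T_1^2/\lambda)^D}{D!},\qquad
\frac{\PP[\Po(T_0)\ge D-\sqrt D]}{q}\le e^\lambda D^{\sqrt D}\Big(\frac{T_0}{\lambda}\Big)^D,
\]
so \eqref{eq:D2} holds for all large $D$ as well. These are strict inequalities between computable real numbers, so a suitable $D$ can be found by search. By \eqref{eq:D1}, the intervals prescribed for $f$ and $W$ have length more than $2$, and
\begin{equation}\label{eq:large}
W\ge D^6,\qquad f\ge\frac{D^{11}}{\eps\,c_1(t)}.
\end{equation}

\begin{definition}\label{def:F}
A \emph{body} of type $B\in\cB$ is the following graph. Take the vertices of $B^{(d)}$, which we call \emph{hubs}. For each edge $g$ of $B^{(d)}$, add $W$ new vertices, called \emph{beads}, and join each of them to the $d$ hubs of $g$. One hub of the root cluster is designated as the \emph{port}.

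Let $\mu=(\mu_B)_{B\in\cB}$ be non-negative integers with sum $D^2$. The graph $F_\mu$ is constructed in three steps.
\begin{enumerate}
\item Take a complete bipartite graph between a set of $D$ vertices, called the \emph{lock}, and a set of $D^3$ vertices, called \emph{keys}.
\item For each key and each $B\in\cB$, add $\mu_B$ new disjoint bodies of type $B$. Join the port of each of them to that key by an edge, called the \emph{link} of the body.
\item Add a path on new vertices, with one end joined to a vertex of the lock, so that the total number of vertices is $f$.
\end{enumerate}
\end{definition}

The number $f_0$ of vertices added in the first two steps satisfies
\begin{equation}\label{eq:f0}
f_0\le(D+D^3+D^5Ld)+D^5LW\le\eps f+Lpdt\,f\le2\eps f,
\end{equation}
by \eqref{eq:fW} and \eqref{eq:large}. So the third step is possible. The graph $F_\mu$ is connected and bipartite. The algorithm of Proposition~\ref{prop:reduction} outputs the family $\mathcal F$ of all graphs $F_\mu$, together with
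\[
a=\lambda+t,\qquad b=T_1 .
\]

An $F_\mu$-factor on $n$ vertices has $\kappa n$ keys, $\kappa n/D^2$ lock vertices, and $N:=\kappa D^2n$ bodies. Put
\[
A=\frac{pdn}{\Delta W}.
\]
We will see that $A$ is roughly the number of potential ports that \Builder can prepare when $M$ halts. By \eqref{eq:fW},
\begin{equation}\label{eq:N}
(1-13\eps)tA\le N\le(1-12\eps)tA .
\end{equation}

\subsection{A Strategy for the Halting Case}\label{subsec:upper}

In this subsection we prove Proposition~\ref{prop:reduction}(a). Suppose that $M$ halts, and let $\Gamma$ be given by Lemma~\ref{lem:local}(a) with $\eta=\eps/2$. This graph may be far larger than every parameter in Setting~\ref{setting}, but it does not depend on $n$.

Say that a vertex of $\Gamma$, or its cluster, has \emph{type} $B$ if its ball of radius $R$ is $B$. Let $\nu_B$ be the proportion of vertices of type $B$. We have
\[
\sum_{B\in\cB}\lfloor(1+\eps)D^2\nu_B\rfloor\ge(1+\eps)(1-\eps/2)D^2-|\cB|\ge D^2 .
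\]
So we can choose $\mu$ with sum $D^2$ such that $\nu_B\ge(1-\eps)\mu_B/D^2$ for all $B\in\cB$. \Builder will build an $F_\mu$-factor.

Before the process starts, he sets aside the following disjoint sets of vertices.
\begin{itemize}
\item There are $2n/f$ sets of size $D$, which are prospective locks. Each is the \emph{target} of its own set of $\lfloor\eps f/2\rfloor$ \emph{candidates}.
\item There are disjoint copies of $\Gamma^{(d)}$, whose vertices are prospective hubs. Each edge of each copy is the target of its own set of $\lceil(1+3\eps)W/p\rceil$ candidates. He takes as many copies as possible, subject to having at most $(1-2\eps)n$ candidates of this kind.
\end{itemize}
For large $n$, the total number $E$ of edges in these copies satisfies $(1-7\eps)pn/W\le E\le n/W$. There are at most $\eps n$ candidates of the first kind. By \eqref{eq:large}, the prospective locks and hubs together have at most $2Dn/f+dn/W\le\eps n$ vertices. So there is room for all these sets.

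A candidate is \emph{retained} if it is offered at least $d/4$ times by time $\lambda/2$. It is \emph{successful} if it is retained and its number of offers by time $\lambda$ is at least the size of its target. A prospective lock is \emph{complete} if it has at least $D^3$ successful candidates. An edge of a copy of $\Gamma^{(d)}$ is \emph{complete} if it has at least $W$ successful candidates. We transfer distances and balls from $\Gamma$ to the clusters of each copy.

\begin{strategy}\label{strategy}
\Builder gives up if one of the following steps cannot be carried out.
\begin{enumerate}
\item Whenever a candidate is offered, he joins it to a new vertex of its target, if one remains. He does this until time $\lambda/2$ for all candidates, and until time $\lambda$ for the retained ones.
\item At time $\lambda/2$ he chooses a set $O$ of size $\lfloor c_0n\rfloor$ that contains all prospective locks, all prospective hubs and all retained candidates. He then plays the first period of Lemma~\ref{lem:paths}, with $h=n/f$, $\ell=f-f_0$ and $u=f_0n/f$.
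\item At time $\lambda$ he selects $n/f$ complete locks, and declares $D^3$ successful candidates of each to be keys. He takes one vertex $z_i$ from each selected lock, and plays the second period of Lemma~\ref{lem:paths} during $(\lambda,\lambda+t]$.
\item Suppose that during $(\lambda,\lambda+t]$ a vertex $c$ is offered in a cluster of some type $B\in\cB$. Suppose also that all edges in the ball of radius $R$ about this cluster are complete, that this ball is vertex-disjoint from all balls accepted so far, and that some key has fewer than $\mu_B$ bodies of type $B$. Then he joins $c$ to such a key and \emph{accepts} the ball. The ball, with $W$ successful candidates for each of its edges, becomes a body of that key with port $c$.
\end{enumerate}
\end{strategy}

After time $\lambda/2$, Steps 1 and 4 use only offers of vertices of $O$, whereas Lemma~\ref{lem:paths} uses none of these. So the steps do not compete for offers.

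\begin{proof}[Proof of Proposition~\ref{prop:reduction}(a)]
By Markov's inequality, a candidate is retained with probability at most $2\lambda/d<\eps$. So w.h.p.\ at most $2\eps n\le c_0n/2$ vertices need to be placed in $O$. The other hypotheses of Lemma~\ref{lem:paths} follow from \eqref{eq:large} and \eqref{eq:f0}, and its first period ends by time $\lambda$. Thus Step 2 can w.h.p.\ be carried out.

Given that a vertex has $j\ge d$ offers by time $\lambda$, the number of them made by time $\lambda/2$ is binomial with parameters $j$ and $1/2$. By Chebyshev's inequality, this number is less than $d/4$ with probability at most $4/j\le\eps$. Hence the candidates are successful independently, with probability at least $(1-\eps)q$ for the first kind and at least $(1-\eps)p$ for the second.

Since $\eps fq\ge10D^3$, a prospective lock has at least $4D^3$ successful candidates in expectation. By Chebyshev's inequality it is complete with probability at least $3/4$. These events are independent, so w.h.p.\ at least $n/f$ locks are complete, and Step 3 can be carried out. Similarly, an edge has at least $(1+\eps)W$ successful candidates in expectation, so it is incomplete with probability at most $2/(\eps^2W)\le\eps/L$.

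Say that a cluster is \emph{hit} if one of its vertices is offered during $(\lambda,\lambda+t]$. Call it \emph{useful} if it is hit, no other cluster within distance $2R$ is hit, and all edges in its ball of radius $R$ are complete. These three conditions are independent. So a cluster is useful with probability at least
\[
(1-e^{-dt/2})(1-Ldt/2)(1-\eps)\ge(1-3\eps)dt/2 .
\]
There are $2E\nu_B/\Delta$ clusters of type $B$. The expected number of useful ones is therefore at least
\[
\frac{2E}{\Delta}\cdot(1-\eps)\frac{\mu_B}{D^2}\cdot(1-3\eps)\frac{dt}2\ge(1-11\eps)\,tA\,\frac{\mu_B}{D^2}.
\]
The copies of $\Gamma^{(d)}$ behave independently, and their number tends to infinity. By the law of large numbers and \eqref{eq:N}, w.h.p.\ there are at least $N\mu_B/D^2=\kappa n\mu_B$ useful clusters of type $B$, for every $B\in\cB$.

When a useful cluster of type $B$ is first hit, its ball is disjoint from all accepted balls, because the central clusters of those balls were hit earlier. So its ball is accepted, unless every key already has $\mu_B$ bodies of type $B$. It follows that w.h.p.\ every key has all its bodies by time $\lambda+t$.

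The selected locks, their keys and their bodies occupy a set $O'\subseteq O$ of exactly $u$ vertices. By Lemma~\ref{lem:paths}, w.h.p.\ the remaining vertices split into paths that complete an $F_\mu$-factor.
\end{proof}

\subsection{A Lower Bound for the Non-Halting Case}\label{subsec:lower}

In this subsection we prove Proposition~\ref{prop:reduction}(b). Suppose that $M$ does not halt. Fix $\mu$ and an arbitrary strategy, and run the process until time $T_1$. The \emph{tail} of an edge is the vertex whose offer first created it. Offers and edges are \emph{early} if they are made by time $T_0$, and \emph{late} otherwise. Note that $T_1-T_0=(1+2\eps)t$. For a vertex $v$, let $\xi_v$ be its total number of offers and $\xi_v^0$ its number of early offers. Let $N^+(v)$ be the set of other ends of the early edges with tail $v$, so that $|N^+(v)|\le\xi_v^0$.

We define three objects, all of which are determined at time $T_0$.
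\begin{itemize}
\item $\cH$ is the $d$-uniform hypergraph on $[n]$ whose edges are the $d$-sets that are contained in $N^+(v)$ for at least $(1-\eps)W$ vertices $v$.
\item $P$ is the set of all potential ports of $\cH$.
\item $U=\bigcup_{c\in P}N^+(c)$.
\end{itemize}

The next claim contains all the probabilistic information that we need.

\begin{claim}\label{claim:events}
W.h.p.\ all of the following hold.
\begin{enumerate}
\item[(E1)] For every $S\subseteq[n]$, at most $2D|S|+\kappa n/D$ edges have their tail in $S$.
\item[(E2)] At most $pn$ vertices have $\xi^0_v\ge d$, and $\sum_{v:\,\xi_v^0>d}\xi_v^0\le\lambda pn$.
\item[(E3)] At most $8tdpn/\lambda$ vertices have both $\xi_v\ge d$ and a late offer.
\item[(E4)] At most $\kappa n/D$ vertices have $\xi_v^0\ge D-\sqrt D$.
\item[(E5)] At most $(1+2\eps)t|P|+\eps tA$ vertices of $P$ have a late offer.
\item[(E6)] At most $|U|/(\sqrt D)!+\kappa n/D$ vertices of $U$ have at least $\sqrt D$ late offers.
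\end{enumerate}
\end{claim}

\begin{proof}
Items (E1)--(E4) follow from the law of large numbers, applied to the independent offer processes of the $n$ vertices. For (E1), we have $\EE[\xi_v\mathbf 1_{\xi_v>2D}]<\kappa/D$ by \eqref{eq:poisson1}, \eqref{eq:D2} and \eqref{eq:fW}. So w.h.p.\ the vertices with more than $2D$ offers have at most $\kappa n/D$ offers in total. For (E2), the inequality $T_0<\lambda$ gives $\PP[\xi_v^0\ge d]<p$ and $\EE[\xi_v^0\mathbf 1_{\xi_v^0>d}]<\lambda p$. For (E3), the probability of the event in question is at most
\begin{align*}
\EE\big[(\xi_v-\xi^0_v)\mathbf 1_{\xi_v\ge d}\big]&=(T_1-T_0)\,\PP[\Po(T_1)\ge d-1]\\
&\le(1+2\eps)t\cdot\frac{2d}{\lambda}\cdot\Big(\frac{T_1}{\lambda}\Big)^dp<\frac{8tdp}{\lambda}.
\end{align*}
Here we used \eqref{eq:poisson2} and $(T_1/\lambda)^d\le e^{2td/\lambda}\le2$. Item (E4) follows from \eqref{eq:D2} and \eqref{eq:fW}.

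For (E5) and (E6), condition on the history up to time $T_0$. This fixes $P$ and $U$, and the numbers of late offers are independent with distribution $\Po((1+2\eps)t)$. In each item the first term bounds the conditional expectation of the count, and the second term is a positive constant times $n$. The conditional variance is at most $n$, so Chebyshev's inequality applies.
\end{proof}

From now on we assume (E1)--(E6), and the argument is deterministic.

\begin{claim}\label{claim:P}
$|P|\le(1-\gamma+4\eps)A$. In particular, $|P|\le A$.
\end{claim}

\begin{proof}
Call a vertex $c$ \emph{exceptional} if $c\in N^+(v)$ for at least $\eps W$ vertices $v$ with $|N^+(v)|>d$. By (E2), the number of exceptional vertices is at most
\[
\frac{\lambda pn}{\eps W}=\frac{\lambda\Delta}{\eps d}A\le\eps A.
\]
Let $C$ be the set of vertices of $P$ that are not exceptional. If an edge $g$ of $\cH$ meets $C$, then at least $(1-2\eps)W$ vertices $v$ satisfy $N^+(v)=g$. By (E2), at most $pn/((1-2\eps)W)$ edges of $\cH$ meet $C$. Lemma~\ref{lem:ports} now gives
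\[
|C|\le\frac{1-\gamma}{1-2\eps}A\le(1-\gamma+3\eps)A.\qedhere
\]
\end{proof}

Suppose, for a contradiction, that \Builder's graph at time $T_1$ contains an $F_\mu$-factor, and fix one. The words lock, key, body, hub, bead, port and link now refer to this factor.

\begin{claim}\label{claim:bodies}
All but at most $\eps tA$ of the bodies have their port in $P$.
\end{claim}

\begin{proof}
Call a bead \emph{bad} unless all of its $d$ edges in the factor are early and have the bead as their tail. The factor has at most $LdN$ hubs. So by (E1), the number of beads with an edge whose tail is a hub is at most
\[
2DLdN+\kappa n/D\le3DLd\cdot tA\le\Delta WtA/\lambda,
\]
where we used \eqref{eq:large} and \eqref{eq:N}. Every other bad bead has at least $d$ offers, one of them late. By (E3) there are at most $8tdpn/\lambda=8\Delta WtA/\lambda$ of those. The bodies are disjoint, so the number of bodies with more than $\eps W$ bad beads is at most $9\Delta tA/(\eps\lambda)\le\eps tA$.

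Consider any other body, of type $B$ say. Each edge of its copy of $B^{(d)}$ is contained in $N^+(v)$ for at least $(1-\eps)W$ beads $v$, and is therefore an edge of $\cH$. So the port of this body belongs to $P$.
\end{proof}

The last claim says that potential ports can rarely guess a key in advance.

\begin{claim}\label{claim:keys}
At most $6\kappa n/D$ keys belong to $U$.
\end{claim}

\begin{proof}
If a key has fewer than $D$ offers, then one of its edges to its lock has its tail in the lock. There are $\kappa n/D^2$ lock vertices, so by (E1) there are at most $3\kappa n/D$ such keys. Every other key has at least $D-\sqrt D$ early offers or at least $\sqrt D$ late offers. By (E4), at most $\kappa n/D$ vertices are of the first kind.

By \eqref{eq:N} we have $A\le2N/t=2\kappa D^2n/t$. Hence (E1) and Claim~\ref{claim:P} give
\[
|U|\le2DA+\kappa n/D\le5\kappa D^3n/t.
\]
By (E6) and \eqref{eq:D1}, at most $2\kappa n/D$ vertices of $U$ are of the second kind.
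\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduction}(b)]
We count the bodies whose port is in $P$, according to how their link was created.
\begin{itemize}
\item The tail of the link is the key. By (E1), there are at most $2D\kappa n+\kappa n/D\le3N/D$ such bodies.
\item The tail is the port, and the link is early. Then the key lies in $U$. Each key has $D^2$ bodies, so by Claim~\ref{claim:keys} there are at most $6N/D$ such bodies.
\item The tail is the port, and the link is late. Distinct bodies have distinct ports. So by (E5) and Claim~\ref{claim:P}, there are at most $(1-\gamma+7\eps)tA$ such bodies.
\end{itemize}
We have $9N/D\le\eps tA$. Adding the bodies excluded by Claim~\ref{claim:bodies}, and using $\gamma\ge30\eps$, we obtain
\[
N\le(1-\gamma+9\eps)tA<(1-13\eps)tA.
\]
This contradicts \eqref{eq:N}. So there is no $F_\mu$-factor at time $T_1$ whenever (E1)--(E6) hold, and they hold w.h.p.
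\end{proof}

\subsection{Completing the Proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given a Turing machine $M$, compute $a$, $b$ and $\mathcal F$ as in Proposition~\ref{prop:reduction}. Then
\begin{equation}\label{eq:gap}
\min_{F\in\mathcal F}\alpha_F\le a\ \text{ if $M$ halts},\qquad \min_{F\in\mathcal F}\alpha_F\ge b\ \text{ otherwise}.
\end{equation}
So approximating the finitely many numbers $\alpha_F$, $F\in\mathcal F$, to within $(b-a)/3$ decides whether $M$ halts.

Conversely, for rational $x$ we have $\alpha_F<x$ if and only if the algorithm of Theorem~\ref{thm:exists} eventually lists a number smaller than $x$. An oracle for the halting problem decides this, and so allows us to find $\alpha_F$ to any accuracy.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
A computable $n_0$ would let us approximate $\alpha_F$ by computing $m_F(n)/n$ for a single $n$. So (a) follows from Theorem~\ref{thm:main}.

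For (b), let $M$ be a machine that searches for a contradiction in ZFC, and let $a$ and $\mathcal F$ be the corresponding output of Proposition~\ref{prop:reduction}. If ZFC is consistent, then $M$ does not halt, and so $\alpha_F>a$ for all $F\in\mathcal F$. The statement \eqref{eq:gap} is provable in ZFC. If ZFC also proved $\alpha_F>a$ for each of the finitely many $F\in\mathcal F$, it would prove its own consistency, contrary to G\"odel's second incompleteness theorem.
\end{proof}

\section{Existence of the Constant}\label{sec:exists}

In this section we prove Theorem~\ref{thm:exists}. Let $F$ be any graph, and put $f=|V(F)|$. For the process on $N$ vertices, consider the largest fraction of the vertices that can be covered by disjoint copies of $F$ at time $\lambda$. Let $\varphi_N(\lambda)$ be the supremum of its expectation over all strategies, and define
\[
\alpha_F=\inf\Big\{\lambda\ge0:\ \sup_N\varphi_N(\lambda)=1\Big\}.
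\]
This is finite by the main theorem of \cite{BGHK}. The following lemma turns a good strategy on one fixed number of vertices into a strategy for all large $n$. Its proof uses the role-switching idea of \cite{BGHK}.

\begin{lemma}\label{lem:blocks}
From $f$ and a rational $\tau>0$ one can compute a rational $\beta=\beta(f,\tau)>0$ with the following property. If $\varphi_N(\lambda)>1-\beta$ for some $N$, then \Builder can w.h.p.\ build an $F$-factor on $n$ vertices by time $\lambda+\tau$.
\end{lemma}

\begin{proof}
Take $\beta=\min\{1/(8f),\,c(f,\tau/f)/4\}$. \Builder forms $\lfloor n/N\rfloor$ disjoint blocks of size $N$, and plays a nearly optimal strategy in each block, independently, until time $\lambda$. By the law of large numbers, w.h.p.\ he obtains disjoint copies of $F$ that leave at most $2\beta n$ vertices uncovered. He splits the uncovered vertices into tuples $(b_1,\dots,b_f)$.

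For $i=1,\dots,f$ in turn, he applies Lemma~\ref{lem:requests} for time $\tau/f$, in order to find a vertex $a_i$ for each tuple. The requests are the tuples, and the teams are the copies of $F$ that have not yet been modified. There are at most $2\beta n/f$ requests and at least $(1-2\beta)n/f-2\beta n\ge n/(2f)$ teams, so the lemma applies. A team serves a tuple by joining one fixed member $a$ to the vertices $a_1,\dots,a_{i-1}$ already found for that tuple, and joining all its other members to $b_i$. Then $b_i$ replaces $a$ in this copy of $F$, and \Builder sets $a_i=a$.

At the end, every $b_i$ lies in a copy of $F$. The freed vertices $a_1,\dots,a_f$ of each tuple form a clique, which contains a further copy of $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exists}]
The upper bound follows from Lemma~\ref{lem:blocks} and the definition of $\alpha_F$.

For the lower bound, fix $\lambda\ge0$ and $\theta>0$. Suppose that for infinitely many $n$, some strategy builds an $F$-factor within $m=\lfloor\lambda n\rfloor$ rounds with probability at least $\theta$. We must show that $\alpha_F\le\lambda$. We may assume that the strategy is deterministic. As in \cite{MS}, \Builder will pretend that a few of the offers were different. We choose these offers by Marton's coupling \cite{Marton}.

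Let $\mathbb Q$ be the law of the sequence of $m$ offers, conditioned on the success of the strategy. Its relative entropy with respect to the uniform law is at most $\log(1/\theta)$. As the real offers $w_1,w_2,\dots$ arrive, \Builder generates a sequence $w_1',w_2',\dots$ with law $\mathbb Q$. He draws $w_i'$, given $w_i$, from an optimal coupling of the uniform law with $\mathbb Q(\,\cdot\mid w'_1,\dots,w'_{i-1})$. By Pinsker's inequality, the Cauchy--Schwarz inequality and the chain rule for relative entropy,
\[
\EE\,|\{i:w_i\ne w'_i\}|\le\sqrt{m\log(1/\theta)/2}=O(\sqrt n).
\]
He runs the given strategy on the sequence $(w_i')$, and adds the prescribed edge whenever $w_i=w'_i$. The simulated graph always contains an $F$-factor, and the real graph lacks only $O(\sqrt n)$ of its edges in expectation. Hence, for every $\lambda'>\lambda$, we have $\varphi_n(\lambda')\to1$ along the given values of $n$. So $\alpha_F\le\lambda$.

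It remains to describe the algorithm. For $N$ divisible by $f$, let $\pi(N,m)$ be the optimal probability of building an $F$-factor on $N$ vertices in $m$ rounds. This is a rational number that can be computed by backward induction. The algorithm searches through all $N$, $m$ and positive rationals $\lambda,\tau$, and lists $\lambda+\tau$ whenever it verifies that
\[
\pi(N,m)\cdot\PP[\Po(\lambda N)\ge m]>1-\beta(f,\tau).
\]
The left-hand side is at most $\varphi_N(\lambda)$, so every listed number is at least $\alpha_F$ by Lemma~\ref{lem:blocks}. Conversely, let $\lambda>\alpha_F$ and $\tau>0$ be rational. By the upper bound already proved, the inequality holds for all large $N$ with $m=\lfloor(\alpha_F+\lambda)N/2\rfloor$. Hence the infimum of the listed numbers is $\alpha_F$.
\end{proof}

\end{document}
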